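\documentclass[a4paper,10pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemm}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{maincor}{Corollary}

\newcommand{\Qq}{\mathbb{Q}}
\newcommand{\Zz}{\mathbb{Z}}
\newcommand{\Ff}{\mathbb{F}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\cl}{\mathrm{cl}}

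\begin{document}

\title{Tensor factors of Tate modules over finitely generated fields of positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An abelian variety without extra endomorphisms can fail to have big monodromy because its Tate module is a tensor product. We prove that over a finitely generated field of positive characteristic each such tensor factor occurs, up to a constant twist, in the Tate module of another abelian variety. As an application we prove the supersingular Mumford--Tate conjecture of Jiang and Shankar for all families whose monodromy acts through tensor products of standard representations of classical groups. The dimension, the Newton polygon and the prime $p$ are arbitrary.
\end{abstract}

\section*{Introduction}

The theorems of Tate, Zarhin and Faltings explain every decomposition of the Tate module of an abelian variety into a direct sum: it is caused by endomorphisms, and the summands belong to abelian varieties again. These theorems are silent about decompositions into a tensor product. This is one of the two reasons why the endomorphism ring does not determine the image of Galois, the other being that a simple group may act through a representation different from its standard one. Mumford's fourfolds, whose Tate module is a tensor product of three planes, are the first example.

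Criteria for big monodromy avoid both phenomena by a hypothesis. Hall \cite{hall} assumes that $\End(A)=\Zz$ and that $A$ has a place of semistable reduction of toric dimension one. Arias-de-Reyna, Gajda and Petersen \cite{agp} carried his theorem over to all finitely generated fields. In this paper we ask what happens when a tensor decomposition is present, and we show that in positive characteristic it always has a geometric cause.

Let $K$ be a finitely generated field of characteristic $p>0$ with absolute Galois group $G_K$, and let $\ell\neq p$ be a prime. For an abelian variety $A/K$ write $H^1(A)$ for the dual of $T_\ell A\otimes\Qb_\ell$. A representation of $G_K$ is {\em Lie irreducible} if its restriction to every open subgroup is irreducible. After a finite extension of $K$, the representation $H^1(A)$ is a sum of Lie irreducible ones. A character of $G_K$ is {\em constant} if it factors through the absolute Galois group of the field of constants of $K$.

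\begin{mainthm}[cf.\ Thm.\ \ref{main}]
Let $A/K$ be an abelian variety. Let $V_1,V_2$ be continuous $\Qb_\ell$-representations of $G_K$ such that $V_1\otimes V_2$ is a Lie irreducible subrepresentation of $H^1(A)$. Then for $i=1,2$ there are an abelian variety $A_i/K$ and a constant character $\chi_i$ such that $V_i\otimes\chi_i$ is a subrepresentation of $H^1(A_i)$.
\end{mainthm}

If $K$ is the function field of a curve $X$ we prove more. After a finite cover the two factors can be moved independently: there is an abelian scheme on a blow-up of $X\times X$ which realizes the {\em external} product of $V_1$ and $V_2$ (Theorem \ref{square}).

One expects that every irreducible lisse sheaf of weight one whose Frobenius eigenvalues are algebraic integers comes from an abelian variety. This is a function field analogue of the Fontaine--Mazur conjecture; see \cite{drinfeld} and \cite{kp} for this circle of questions. The results known to us concern sheaves of rank two and go back to Drinfeld's modular curves. The Main Theorem confirms the expectation, up to a constant twist, for all tensor factors as above, in any rank.

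The proof uses an extension technique which we take from Krishnamoorthy and P\'al \cite{kp}. An abelian scheme on an ample curve in a variety spreads out, by Serre--Tate theory and algebraization, as soon as its polarized $p$-divisible group does. In our situation the abelian scheme is given on the diagonal of $X\times X$, which is far from ample. The new idea is to place a second copy of it on the graph of a high power of Frobenius. At a point where the two curves meet, the copies have to be glued by the Frobenius of $V_2$ alone. At most points this operator is a polynomial in the Frobenius of $V_1\otimes V_2$, and hence a true quasi-isogeny. These points are numerous enough for the union of the two curves to support a big divisor. Partial Frobenius maps are of course familiar from Drinfeld's work on shtukas, and the intersection numbers are those in Weil's proof of the Riemann hypothesis for curves.

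Our application concerns the Mumford--Tate conjecture in characteristic $p$. Let $\cA\to Y$ be an abelian scheme over a smooth connected variety over a finite field, and suppose that a geometric fibre $\cA_x$ is supersingular. Then $\End(\cA_x)\otimes\Qq$ is a $\Qq$-form of the endomorphism algebra of the first cohomology of $\cA_x$, both $\ell$-adic and crystalline. Jiang and Shankar \cite{js} conjecture that the connected geometric monodromy groups of $\cA$ are defined over $\Qq$ with respect to this form, and that they all come from the same $\Qq$-group. Building on \cite{jiang}, they prove this for generically ordinary families inside a GSpin Shimura variety. We say that the monodromy is {\em of standard type} if each of its simple factors over $\Qb_\ell$ is a classical group which acts through copies of its standard representation, the dual of it, and the trivial representation. Different factors may be combined by arbitrary tensor products.

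\begin{maincor}[cf.\ Cor.\ \ref{ssmt}]
The supersingular Mumford--Tate conjecture holds for every abelian scheme whose monodromy is of standard type.
\end{maincor}

This covers, for instance, the monodromy groups $\mathrm{Sp}_{2m}\otimes\mathrm{SO}_n$ and $\mathrm{SL}_m\otimes\mathrm{SL}_n$, and the fourfolds called of cohomological Mumford type in \cite{bj}. For an arbitrary family we show that a canonical ``classical hull'' of the monodromy is rational and independent of the prime (Theorem \ref{hull}). We do not prove the conjecture in full: simple factors acting through non-standard representations remain open. Our method also gives nothing over number fields.

Section 1 collects the results we quote. Section 2 deals with the extension of abelian schemes and $p$-divisible groups. The Main Theorem is proved in Section 3 and the Corollary in Section 4. An appendix proves the algebraization theorem in the form in which we need it.

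\section{Notation and background material}

We fix $q=p^a$ and a prime $\ell\neq p$. Varieties are defined over $\Ff_q$, and $\Fr$ denotes the $q$-power Frobenius of a variety. A {\em sheaf} is a lisse $\Qb_\ell$-sheaf. Frobenius elements are geometric. When we pass to a cover, we replace $\Ff_q$ by the new field of constants.

Let $Y$ be a smooth connected variety and $v$ a prime number. A {\em $v$-adic coefficient object} on $Y$ is a lisse $\Qb_v$-sheaf if $v\neq p$, and an overconvergent $F$-isocrystal with coefficients in $\Qb_p$ if $v=p$. It has a Frobenius polynomial at each closed point. The {\em monodromy algebra} of a semisimple coefficient object is the Lie algebra of its geometric monodromy group. It is semisimple, it equals the derived algebra of the Lie algebra of the arithmetic monodromy group, and it does not change under finite \'etale covers (\cite[1.3]{weil2}, \cite{daddezio}). A sheaf of rank one is a constant twist of a sheaf of finite order \cite[1.3.4]{weil2}. Hence every irreducible sheaf has a constant twist with determinant of finite order.

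For an abelian scheme $\cA/Y$ we denote by $H^1(\cA)$ the sheaf of first cohomology and by $D(\cA)$ the contravariant Dieudonn\'e $F$-isocrystal. We write $\End^0$ and $\Hom^0$ for $\End\otimes\Qq$ and $\Hom\otimes\Qq$. An {\em $E$-structure} on $\cA$, for a number field $E$, is a homomorphism $E\to\End^0(\cA)$. Each embedding $\tau:E\to\Qb_v$ then cuts out a $v$-adic coefficient object $H_\tau(\cA)$ in the first cohomology. Its Frobenius polynomials are the images under $\tau$ of polynomials in $E[T]$ which do not depend on $\tau$. If $E$ is a CM field with complex conjugation $c$, then $\cA$ has an {\em $E$-polarization}, that is, a polarization whose Rosati involution induces $c$ on $E$ \cite[\S 9]{kottwitz}.

\begin{thm}\label{tate}{\bf (Tate, Zarhin, Mori; cf.\ \cite[Ch.\ XII]{mb})}
For abelian schemes $\cA,\cB$ over $Y$, the sheaf $H^1(\cA)$ is semisimple and $\Hom(\cA,\cB)\otimes\Qb_\ell=\Hom(H^1(\cB),H^1(\cA))$.
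\end{thm}

The next theorem summarizes results of \cite{lafforgue}, \cite{deligne}, \cite{drinfeld}, \cite{abe}, \cite{kedlaya}, \cite{chin} and \cite{daddezio}.

\begin{thm}\label{comp}
\begin{enumerate}
\item[a)] If $\cF$ is an irreducible sheaf on $Y$ with determinant of finite order, then its Frobenius polynomials have coefficients in one number field. Their roots are units at all finite places not above $p$, and all their complex absolute values are $1$.
\item[b)] Let $\cF$ be a semisimple sheaf whose Frobenius polynomials have coefficients in a number field $E\subset\Qb_\ell$ and roots which are units away from $p$. For every $\tau:E\to\Qb_v$ there is a semisimple coefficient object $\cF_\tau$, unique up to isomorphism, whose Frobenius polynomials are the images under $\tau$ of those of $\cF$. If $\cF$ is irreducible, so is $\cF_\tau$.
\item[c)] The monodromy algebras of $\cF$ and $\cF_\tau$, together with their tautological representations, arise by extension of scalars from one Lie algebra and one representation over $\Qb$.
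\end{enumerate}
\end{thm}

We call $\cF_\tau$ a {\em companion} of $\cF$. If $\cF$ is irreducible, then every coefficient object with the Frobenius polynomials of $\cF_\tau$ has irreducible semisimplification, and is therefore isomorphic to $\cF_\tau$. We will use this repeatedly.

By a {\em lattice} in an $F$-isocrystal we mean a crystal of finite locally free modules which spans it. A {\em Dieudonn\'e lattice} is one which is stable under $F$ and $V=pF^{-1}$.

\begin{thm}\label{dieu}
Let $D$ be an $F$-isocrystal on $Y$.
\begin{enumerate}
\item[a)] {\rm (\cite{dejong})} The Dieudonn\'e functor is an anti-equivalence between $p$-divisible groups and Dieudonn\'e crystals on $Y$.
\item[b)] {\rm (\cite{katz})} The slopes of $D$ are constant on a dense open subset. At every point they lie between the smallest and the largest generic slope.
\item[c)] {\rm (\cite{katz}, \cite[\S 5]{kp})} If all slopes lie in $[0,1]$, then $D$ has a Dieudonn\'e lattice outside a closed subset of codimension at least $2$.
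\end{enumerate}
\end{thm}

Finally, recall that every sheaf and every $F$-isocrystal $\cF$ comes with an isomorphism $\phi^n:(\Fr^n)^*\cF\to\cF$ for each $n\ge1$. For isocrystals it is the $an$-th iterate of $F$. At a closed point $y$ of degree $m$ dividing $n$, it induces the $(n/m)$-th power of the Frobenius at $y$.

\section{Extension properties of abelian schemes}

\begin{defi}
Let $Y$ be a smooth projective connected variety of dimension at least $2$. We call a connected reduced curve $C\subset Y$ {\em positive} in either of the following cases.
\begin{enumerate}
\item[i)] $Y$ is a surface, the components $C_k$ of $C$ are smooth, and $C$ is the support of an effective divisor $H$ with $H\cdot C_k>0$ for all $k$.
\item[ii)] $C$ is a smooth linear section of $Y$ in some projective embedding.
\end{enumerate}
\end{defi}

The following statement belongs to the theory of formal rational functions of Hironaka, Matsumura and Hartshorne (\cite{hm}, \cite{hartshorne}). We prove it in the Appendix.

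\begin{thm}\label{alg}
Let $C\subset Y$ be positive and let $\hat Y$ be the formal completion of $Y$ along $C$. Every morphism from $\hat Y$ to a quasi-projective scheme over $\Ff_q$ extends to a Zariski open neighbourhood of $C$. For every such neighbourhood $U$ the map $\pi_1(C)\to\pi_1(U)$ is surjective.
\end{thm}

A {\em level structure} will always be a trivialization of the $\ell^2$-torsion. Abelian schemes of given dimension with a level structure and a polarization of given degree have a quasi-projective fine moduli space $M$ over $\Ff_q$, also when $p$ divides the degree \cite[Ch.\ 7]{git}. The argument for the next proposition is that of \cite{kp}.

\begin{prop}\label{ext}
Let $C\subset Y$ be positive. Let $\cG$ be a $p$-divisible group on an open neighbourhood of $C$ and $\Psi:\cG\to\cG^\vee$ a quasi-isogeny. Let $B/C$ be an abelian scheme with a level structure and a polarization $\mu$. Assume that there is an isomorphism $B[p^\infty]\cong\cG|_C$ which carries $\mu$ to $\Psi$. Then $B$, its level structure and a multiple of $\mu$ extend to an open neighbourhood of $C$.
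\end{prop}

{\em Proof.} Multiply $\mu$ and $\Psi$ by a power of $p$ so that $\Psi$ becomes a homomorphism. By the theorem of Serre and Tate \cite[1.2.1]{katzst}, the pair $(\cG,\Psi)$ determines compatible lifts of $(B,\mu)$ to all infinitesimal neighbourhoods of $C$. A homomorphism which lifts a polarization is a polarization, and the level structure lifts uniquely. We obtain a morphism $\hat Y\to M$ and apply Theorem \ref{alg}.\hfill$\Box$

The curve to which we want to apply this is rigid, so it may pass through the points excluded in Theorem \ref{dieu} c). These points can be removed by blowing up.

\begin{lemm}\label{blowup}
Let $S$ be a smooth projective surface and $\cD$ an $F$-isocrystal on $S$ with slopes in $[0,1]$ which has a lattice on all of $S$. Then there are a sequence of blow-ups of closed points $S'\to S$ and a $p$-divisible group on $S'$ whose $F$-isocrystal is the pullback of $\cD$.
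\end{lemm}

{\em Proof.} We describe crystals as modules with topologically quasi-nilpotent integrable connection on local smooth formal lifts. Let $L$ be a lattice on $S$, and let $N$ be a Dieudonn\'e lattice on a dense open subset $U$. After scaling, $L\subset N\subset p^{-k}L$ on $U$. Put $N_j=N\cap p^{-j}L$. Then $N_0=L$, $N_k=N$ and $N_j\subset N_{j+1}\subset p^{-1}N_j$. We show by induction that, after shrinking $U$, the crystal $N_j$ extends to a lattice on a blow-up of $S$.

Suppose that this has been achieved for $N_j$. Then $p^{-1}N_j/N_j$ is a vector bundle with connection, and $N_{j+1}/N_j$ is a horizontal subbundle of it on a dense open subset. Resolve the corresponding rational section of the Grassmann bundle by blowing up points, and pull back $N_j$. The subbundle now extends to a subbundle on the whole surface, which is horizontal because it is so generically. On each local lift, its preimage in $p^{-1}N_j$ is locally free and stable under the connection. These preimages are preserved by the Taylor isomorphisms between lifts. They define a lattice which extends $N_{j+1}$.

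In the end $N$ extends to a lattice on some $S'$. Locally $F$ and $V$ are given by matrices over $R[1/p]$, where $R$ is a smooth formal lift of a connected affine open subset. The entries are integral at the generic point of $R/p$, so they lie in $R$. Thus we have a Dieudonn\'e lattice, and Theorem \ref{dieu} a) applies.\hfill$\Box$

\section{Separation of tensor factors}

We first show that a tensor decomposition is incompatible with degeneration. This explains why such decompositions play no role for the abelian varieties of \cite{hall} and \cite{agp}. The integrality argument in the proof is Deligne's \cite[1.10]{weil2}.

\begin{lemm}\label{goodred}
Let $\cA$ be an abelian scheme over a smooth curve $U$. Let $\cF_1,\cF_2$ be sheaves of rank at least $2$ on $U$ such that $\cF_1\otimes\cF_2$ is a Lie irreducible summand of $H^1(\cA)$. Then the inertia groups at the points at infinity act on $\cF_1$ and $\cF_2$ through finite quotients.
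\end{lemm}

{\em Proof.} By symmetry it is enough to treat $\cF_1$. Twist the two sheaves by mutually inverse constant characters so that $\det\cF_2$ has finite order. All Frobenius eigenvalues are then algebraic. Suppose that the assertion fails at a point $s$. After a finite cover the inertia group $I_s$ acts unipotently on $\cF_1$, with logarithm $N\neq0$.

Let $\nu$ be a valuation of $\Qb_\ell$ with $\nu(q)=1$. The slopes at a closed point $y$ are the numbers $\nu(\alpha)/\deg y$, where $\alpha$ runs through the Frobenius eigenvalues. Apply Theorem \ref{dieu} b) to the crystalline companions, and let $w_i$ be the difference between the largest and the smallest generic slope of $\cF_i$. The slopes of $H^1(\cA)$ lie in $[0,1]$, so $w_1+w_2\le1$.

Let $\cE$ be the constant twist of $\End(\cF_1)$ by $q^{w_1}$. Its Frobenius eigenvalues at all closed points are $\nu$-integral. Hence its $L$-function is a power series with $\nu$-integral coefficients, and the eigenvalues of Frobenius on the geometric cohomology groups $H^0$ and $H^2_c$ are $\nu$-integral. By the trace formula the same holds for $H^1_c$. The exact sequence
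$$H^0(U_{\overline{\Ff}_q},\cE)\to\bigoplus_{\bar s}\cE^{I_{\bar s}}\to H^1_c(U_{\overline{\Ff}_q},\cE),$$
where $\bar s$ runs through the geometric points at infinity, shows that the Frobenius eigenvalues on $\cE^{I_s}$ are $\nu$-integral. But $N$ is an eigenvector in this space with eigenvalue $q^{(w_1-1)\deg s}$. Therefore $w_1\ge1$ and $w_2=0$.

This holds for every $\nu$. As $\det\cF_2$ has finite order, all Frobenius eigenvalues of $\cF_2$ are units above $p$. By Theorem \ref{comp} a) they are roots of unity of bounded degree. By Chebotarev's theorem only finitely many characteristic polynomials occur in the monodromy group of $\cF_2$. This group is reductive, so it is finite. This is impossible, since $\cF_2$ is Lie irreducible of rank at least $2$.\hfill$\Box$

\begin{defi}\label{datum}
A {\em tensor datum} on a smooth projective geometrically connected variety $Y$ consists of two sheaves $\cF_1,\cF_2$ of rank at least $2$, a CM field $E$ which is Galois over $\Qq$, an embedding $\iota:E\to\Qb_\ell$, and an abelian scheme $\cA$ with $E$-structure on a dense open subset of $Y$, subject to the following conditions.
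\begin{enumerate}
\item[i)] $H_\iota(\cA)\cong\cF_1\otimes\cF_2$, and this sheaf is Lie irreducible. The geometric monodromy group of $\cF_1\oplus\cF_2$ is connected, and $\det\cF_2$ has finite order.
\item[ii)] The Frobenius polynomials of $\cF_1$ and $\cF_2$ have coefficients in $E$, and the crystalline companions are defined over the completions of $E$.
\item[iii)] For each $\tau:E\to\Qb_\ell$ the companions $\cF_{1,\tau}$ and $\cF_{2,\tau}$ have lattices on which $\pi_1(Y)$ acts trivially modulo $\ell^2$.
\end{enumerate}
\end{defi}

These conditions are preserved under connected finite \'etale covers and under enlarging $E$, where $\cA$ is replaced by the corresponding Serre tensor product.

\begin{lemm}\label{exist}
Let $\cA_0$ be an abelian scheme over a smooth connected variety $Y_0$. Let $\cF_1,\cF_2$ be sheaves of rank at least $2$ whose tensor product is a Lie irreducible summand of $H^1(\cA_0)$. After twisting them by mutually inverse constant characters and pulling back along a generically \'etale alteration of $Y_0$, they extend to a tensor datum on a smooth compactification. If $Y_0$ is a curve, a finite \'etale cover suffices.
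\end{lemm}

{\em Proof.} Twist so that $\det\cF_2$ has finite order. By Theorem \ref{comp} a), the sheaves $\cF_1$ and $\cF_2$ are pure of weights $1$ and $0$, their Frobenius eigenvalues are units away from $p$, and their Frobenius polynomials lie in a number field. By purity this field lies in a CM field. The centre of $\End^0(\cA_0)$ is a product of totally real and CM fields, and every central simple algebra over a number field has a cyclotomic splitting field. So we can choose a CM field $E$ which also splits $\End^0(\cA_0)$. By Theorem \ref{tate} an idempotent of $\End^0(\cA_0)\otimes E$ cuts out a factor $\cA$ of $\cA_0\otimes\cO_E$ with $H_\iota(\cA)\cong\cF_1\otimes\cF_2$.

After a finite \'etale cover, i) and iii) hold on $Y_0$. The image of $\pi_1(Y_0)$ on $\cF_1\oplus\cF_2$ is then a torsion free pro-$\ell$ group. By \cite{alter} we may assume that $Y_0$ is the complement of a strict normal crossings divisor in a smooth projective variety $Y$. Take a smooth curve in $Y$ which is a linear section transversal to the boundary. Restriction to this curve preserves the image of $\pi_1$ by the tame Lefschetz theorem \cite{ek}, and it preserves the images of the inertia groups by Abhyankar's lemma. By Lemma \ref{goodred} the latter are finite, hence trivial. By purity of the branch locus, $\cF_1$ and $\cF_2$ extend to $Y$.

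Their finitely many crystalline companions on $Y$ are defined over a finite extension of $\Qq_p$. By Krasner's lemma this extension lies in the completions of a totally real Galois field. We adjoin this field to $E$ and obtain ii).\hfill$\Box$

Fix a tensor datum on $Y$ and put $E_p=E\otimes\Qq_p$. By ii) the crystalline companions of $\cF_i$ are the components of an $F$-isocrystal $D_i$ on $Y$ with an action of $E_p$. Tensor products of such objects will be taken over $E_p$. By irreducibility we can fix isomorphisms
$$\theta_\tau:\cF_{1,\tau}\otimes\cF_{2,\tau}\to H_\tau(\cA)\quad(v\ne p),\qquad\theta:D_1\otimes D_2\to D(\cA).$$
On $Y\times Y$ we consider the $F$-isocrystal
$$\cD=D_1\boxtimes D_2=\mathrm{pr}_1^*D_1\otimes\mathrm{pr}_2^*D_2.$$
We call a pairing of an $F$-isocrystal with itself {\em hermitian} if it takes values in the Tate object $\cO(-1)$ and if the adjoint of $e\in E_p$ is $c(e)$.

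\begin{lemm}\label{pairing}
\begin{enumerate}
\item[a)] The slopes of $\cD$ lie in $[0,1]$.
\item[b)] There is a perfect hermitian pairing $\Psi$ on $\cD$ which is respected by the isomorphisms $1\otimes\phi^n:(1\times\Fr^n)^*\cD\to\cD$.
\item[c)] Let $Z\to Y\times Y$ be a morphism from a smooth connected variety on which $\cF_1\boxtimes\cF_2$ is irreducible. Then every perfect hermitian pairing on $\cD|_Z$ is $\Psi(e\,\cdot,\cdot)$ for some $e\in E_p^\times$.
\end{enumerate}
\end{lemm}

{\em Proof.} a) Fix a place of $E$ above $p$, and let $a_i\le b_i$ be the extreme generic slopes of the corresponding component of $D_i$. Since $D_1\otimes D_2\cong D(\cA)$ generically, we have $a_1+a_2\ge0$ and $b_1+b_2\le1$. Now use Theorem \ref{dieu} b).

b) The sheaf $\cF_2$ is pure of weight $0$, so $c$ transforms its Frobenius polynomials into those of its dual. Hence there is a perfect $c$-sesquilinear pairing $\psi_2$ on $D_2$ with values in $E_p\otimes\cO$. In the same way there is such a pairing $\psi_1$ on $D_1$ with values in $E_p\otimes\cO(-1)$. Put $\Psi=\mathrm{Tr}_{E_p/\Qq_p}(\psi_1\boxtimes\psi_2)$. As $\psi_2$ involves no twist, $\phi^n$ is an isometry for it.

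c) The components of $\cD|_Z$ are absolutely irreducible by Theorem \ref{comp} b), so this is Schur's lemma.\hfill$\Box$

Suppose now that $Y=X$ is a curve. For $y\in X(\Ff_{q^n})$ let $\alpha_1,\alpha_2,\dots$ and $\beta_1,\beta_2,\dots$ be the eigenvalues of $\phi^n$ on the stalks of $\cF_1$ and $\cF_2$ at $y$. We call $y$ {\em separating} if $\alpha_i\beta_j=\alpha_k\beta_l$ implies $\beta_j=\beta_l$. This depends only on $n$ and on the closed point below $y$.

\begin{lemm}\label{sep}
For every $\varepsilon>0$ there are arbitrarily large $n$ such that at most $\varepsilon q^n$ points of $X(\Ff_{q^n})$ are not separating.
\end{lemm}

{\em Proof.} Let $G_i$ be the geometric monodromy group of $\End(\cF_i)$, and let $G\subset G_1\times G_2$ be that of $\End(\cF_1)\oplus\End(\cF_2)$. These are connected adjoint groups. If a simple factor of $G$ mapped nontrivially to both $G_1$ and $G_2$, its adjoint representation would occur in both $\End(\cF_1)$ and $\End(\cF_2)$. This would give a non-scalar geometric endomorphism of $\cF_1\otimes\cF_2$, which is excluded by Lie irreducibility. So $G=G_1\times G_2$. After a finite extension of $\Ff_q$, which only restricts $n$ to the multiples of some integer, the arithmetic image $\Pi$ of $\pi_1(X)$ lies in $G$.

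On a maximal torus $T_1\times T_2$ of $G$ consider the function $\prod(1-\omega_1\omega_2)$. Here $\omega_1$ runs through all weights of $\End(\cF_1)$, and $\omega_2$ through the nontrivial weights of $\End(\cF_2)$. This function is nonzero and invariant under the Weyl group, so it extends to a nonzero class function on $G$. It vanishes at the Frobenius element of every point which is not separating. Let $Z\subset\Pi$ be its zero set.

The geometric image $\Pi^0\subset\Pi$ is a compact $\ell$-adic Lie group, and each of its open subsets is Zariski dense in $G$ or empty. Hence $Z\cap\Pi^0$ has Haar measure zero. As $Z$ is closed, there is an open normal subgroup $\Pi'\subset\Pi$ such that $Z\Pi'\cap\Pi^0$ has measure less than $\varepsilon/2$. Let $n$ tend to infinity through the multiples of $[\Pi:\Pi^0\Pi']$. By Chebotarev's theorem the Frobenius classes of the points of $X(\Ff_{q^n})$ become equidistributed in $\Pi^0\Pi'/\Pi'$. The lemma follows.\hfill$\Box$

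We come to the central construction.

\begin{thm}\label{square}
Let a tensor datum on a curve $X$ be given. Then there are a birational morphism $b:S\to X\times X$ from a smooth projective surface and an abelian scheme $\cB/S$ with an $E$-structure, an $E$-polarization and a level structure such that the following hold.
\begin{enumerate}
\item[i)] $H_\tau(\cB)\cong b^*(\cF_{1,\tau}\boxtimes\cF_{2,\tau})$ for every prime $v$ and every $\tau:E\to\Qb_v$.
\item[ii)] The restriction of $\cB$ to the strict transform of the diagonal is $E$-isogenous to $\cA$.
\end{enumerate}
\end{thm}

{\em Proof.} The sheaves $H_\tau(\cA)$ for $\tau:E\to\Qb_\ell$ are unramified on $X$. So $\cA$ extends to $X$ by the criterion of N\'eron--Ogg--Shafarevich.

{\em Step 1: the $p$-divisible group.} Each $D_i$ has a lattice stable under $\cO_E\otimes\Zz_p$. Indeed, take the double dual of a stable coherent crystal spanning $D_i$; it is locally free because the formal lifts of $X$ are regular of dimension $2$. The lifts remain regular after tensoring with $\cO_E\otimes\Zz_p$, so these lattices are also locally free over the larger rings. Their external product over $\cO_E\otimes\Zz_p$ is therefore a lattice in $\cD$. Lemmas \ref{pairing} and \ref{blowup} give a sequence of blow-ups $S_1\to X\times X$ and a $p$-divisible group $\cG$ on $S_1$ with $F$-isocrystal $\cD$. We keep the names $\cG$ and $\cD$ for all pullbacks.

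{\em Step 2: the curve.} Let $\gamma$ be the genus of $X$. Put $h=4\gamma+3$ and $\varepsilon=1/(8h)$. Choose a large $n$ as in Lemma \ref{sep} and put $Q=q^n$. In $X\times X$ let $\Delta$ be the diagonal and $\Gamma$ the image of $x\mapsto(x,\Fr^nx)$. Both are isomorphic to $X$ by the first projection. They meet transversally in the points $(y,y)$ with $y\in X(\Ff_Q)$, and
$$\Delta^2=2-2\gamma,\qquad\Gamma^2=(2-2\gamma)Q,\qquad\Delta\cdot\Gamma=Q+O(\sqrt Q).$$
The surface $S_1$ does not depend on $n$. Passing to strict transforms in $S_1$ therefore changes these three numbers by bounded amounts. The remaining intersection points lie in the locus where $S_1\to X\times X$ is an isomorphism. Blow up those among them which are not separating. Call the resulting surface $S_2$, and let $C_1,C_2\subset S_2$ be the strict transforms of $\Delta,\Gamma$. For large $n$ we have
$$C_1^2\ge-2\varepsilon Q,\qquad C_2^2\ge-(2\gamma+1)Q,\qquad C_1\cdot C_2\ge Q/2.$$
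The divisor $H=hC_1+C_2$ satisfies $H\cdot C_1\ge Q/4$ and $H\cdot C_2\ge Q/2$. So $C=C_1\cup C_2$ is a positive curve, and all its nodes are separating points. We identify $C_1$ and $C_2$ with $X$.

{\em Step 3: the gluing maps.} Let $y$ be a closed point of $C_1\cap C_2$, and let $\pi_y$ be the $Q$-power Frobenius endomorphism of $\cA_y$. Since $y$ is separating, $\alpha_i\beta_j\mapsto\beta_j$ is a well defined function. It commutes with the action of $\mathrm{Gal}(\Qb/E)$. Its Lagrange interpolation polynomial $P_y$ therefore lies in $E[T]$. Put
$$u_y=P_y(\pi_y)\in\End^0(\cA_y).$$
The endomorphism $\pi_y$ is semisimple and acts on $H_\tau(\cA)_y$ as $\phi^n\otimes\phi^n$. So both tensor factors of this operator are semisimple, and we conclude:
\begin{equation}\label{partial}
\text{$u_y$ acts as $1\otimes\phi^n$ on $D(\cA)_y$ and on every $H_\tau(\cA)_y$.}
\end{equation}
In particular $u_y$ is an $E$-linear quasi-isogeny.

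We arrange that the $u_y$ are integral away from $p$. Let $v\neq p$ be a prime. Choose $\pi_1(X)$-stable lattices $T_{i,\tau}$ in $\cF_{i,\tau}$ for all $\tau:E\to\Qb_v$. The intersection of $\bigoplus_\tau T_{1,\tau}\otimes T_{2,\tau}$ with the first $\Qq_v$-cohomology of $\cA$ is a lisse $\Zz_v$-lattice. By (\ref{partial}) its stalk at each node $y$ is preserved by $u_y^{\pm1}$. After an isogeny of $v$-power degree, this lattice is the first $\Zz_v$-cohomology of $\cA$. We make this change for $v=\ell$, using the lattices of Definition \ref{datum} iii). We also make it for the finitely many other primes $v\ne p$ at which some $u_y^{\pm1}$ is not integral. Then every $u_y$ is a unit of $\End(\cA_y)[1/p]$, the abelian scheme $\cA$ has a level structure, and every $u_y$ respects it.

Choose an $E$-polarization $\lambda$ of $\cA$. By Lemma \ref{pairing} c) we can rescale $\Psi$ by an element of $E_p^\times$ so that $\theta$ carries $\Psi|_\Delta$ to the pairing defined by $\lambda$. We regard $\Psi$ also as a quasi-isogeny $\cG\to\cG^\vee$.

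{\em Step 4: the abelian scheme on $C$.} We have isomorphisms
$$\theta_1=\theta:\cD|_{C_1}\to D(\cA),\qquad\theta_2=\theta\circ(1\otimes\phi^n):\cD|_{C_2}\to D(\cA).$$
By Theorem \ref{dieu} a) they come from quasi-isogenies $\rho_k:\cA[p^\infty]\to\cG|_{C_k}$. Both carry $\lambda$ to $\Psi$, by Lemma \ref{pairing} b). By (\ref{partial}) we have $\rho_2=\rho_1\circ u_y$ at each node $y$.

There are abelian schemes $B_k/C_k$ with $B_k[p^\infty]=\cG|_{C_k}$ and quasi-isogenies $r_k:\cA\to B_k$ which induce $\rho_k$ and are isomorphisms away from $p$. At a node $y$ consider
$$g_y=r_1\circ u_y\circ r_2^{-1}:B_{2,y}\to B_{1,y}.$$
It induces the identity of $\cG_y$ and an isomorphism on all Tate modules prime to $p$. So it is an isomorphism of abelian varieties. It respects the level structures inherited from $\cA$. After multiplying $\lambda$ and $\Psi$ by a power of $p$, the polarization $\lambda$ induces polarizations of $B_1$ and $B_2$. These are matched by $g_y$, since both induce $\Psi$ on $\cG_y$.

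The two classifying morphisms $C_k\to M$ thus agree on the reduced scheme $C_1\cap C_2$, and they glue to a morphism $C\to M$. We obtain a polarized abelian scheme $B/C$ with level structure. The identifications $B_k[p^\infty]=\cG|_{C_k}$ glue to an isomorphism $B[p^\infty]\cong\cG|_C$ which carries the polarization to $\Psi$. The $E$-structures glue as well.

The sheaf $H^1(B)$ is obtained from two copies of $H^1(\cA)$ by gluing along the maps $u_y$. By (\ref{partial}), the restriction to $C$ of $\bigoplus_{\tau:E\to\Qb_\ell}\cF_{1,\tau}\boxtimes\cF_{2,\tau}$ has the same description, with $\theta_\tau$ and $\theta_\tau\circ(1\otimes\phi^n)$ in place of $\theta_1$ and $\theta_2$. Hence there is an $E$-linear isomorphism
\begin{equation}\label{onC}
H^1(B)\cong\bigoplus_{\tau:E\to\Qb_\ell}(\cF_{1,\tau}\boxtimes\cF_{2,\tau})|_C.
\end{equation}

{\em Step 5: the abelian scheme on the surface.} By Proposition \ref{ext}, $B$ extends to a polarized abelian scheme $\cB$ with level structure on an open neighbourhood $U$ of $C$ in $S_2$. Since $\pi_1(C)\to\pi_1(U)$ is surjective, (\ref{onC}) extends to $U$. For the same reason, and by Theorem \ref{tate}, the injection $\End^0(\cB)\to\End^0(B)$ becomes surjective after tensoring with $\Qb_\ell$. So it is bijective, and $\cB$ has an $E$-structure. Its polarization is an $E$-polarization, as one checks on $C_1$.

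Let $\overline M$ be a projective closure of $M$. Blow up points of $S_2\setminus U$ to obtain a surface $S$ on which $U\to M$ extends to a morphism $S\to\overline M$. Every point of $S\setminus U$ is the centre of a discrete valuation of the function field. The sheaf $H^1(\cB)$ comes from $X\times X$, so $\cB$ has good reduction at this valuation, and the polarization and the level structure extend. Hence $S$ maps into $M$, and $\cB$ extends to $S$.

Assertion ii) holds by construction. We have proved i) for $\tau=\iota$. The sheaf $b^*(\cF_1\boxtimes\cF_2)$ is irreducible, because its restriction to the diagonal is. So i) follows for all $\tau$ by comparing Frobenius polynomials.\hfill$\Box$

\begin{thm}\label{main}
Let $K$ be a finitely generated field of characteristic $p$ and $A/K$ an abelian variety. Let $V_1,V_2$ be continuous $\Qb_\ell$-representations of $G_K$ such that $V_1\otimes V_2$ is a Lie irreducible subrepresentation of $H^1(A)$. Then each $V_i$ has a constant twist which is a subrepresentation of $H^1(A_i)$ for some abelian variety $A_i/K$.
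\end{thm}

{\em Proof.} By symmetry it is enough to treat $V_1$. We may replace $K$ by a finite separable extension $K'$. Indeed, a constant character of $G_{K'}$ extends to a constant character of $G_K$, and we return to $K$ by Weil restriction and Frobenius reciprocity. So we may assume that $G_K$ acts on $V_1$ and $V_2$ through torsion free pro-$\ell$ groups.

Spread $A$ out to an abelian scheme over a smooth variety $Y_0$. The inertia group of a prime divisor of $Y_0$ acts trivially on $V_1\otimes V_2$, hence by scalars on $V_i$. This gives a character of $\Zz_\ell(1)$ which is invariant under the Galois group of a finitely generated field. Such a character has finite order, so it is trivial here. By purity $V_1$ and $V_2$ define sheaves $\cF_1$ and $\cF_2$ on $Y_0$.

If one of them has rank one, it becomes constant over a finite extension. If this is $V_2$, we take $A_1=A$. If it is $V_1$, we take a constant elliptic curve. Otherwise Lemma \ref{exist} allows us to assume that we have a tensor datum on a projective variety $Y$ with function field $K$.

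It is now enough to realize $\cF_1\otimes(\cF_2)_y$, for some point $y\in Y(\Ff_q)$, in an abelian scheme over a dense open subset of $Y$. An eigenvector of Frobenius in $(\cF_2)_y$ then gives the required twist of $\cF_1$. If $Y$ is a curve, we enlarge $\Ff_q$, choose any $y$, and restrict the abelian scheme of Theorem \ref{square} to the strict transform of $Y\times\{y\}$.

Let $\dim Y\ge2$. By Lemma \ref{pairing} and Theorem \ref{dieu}, $\cD$ comes from a $p$-divisible group $\cG$ on an open subset $\Omega\subset Y\times Y$ whose complement has codimension at least $2$. The graphs of the maps $\Fr^n$ are Zariski dense in $Y\times Y$, because elements of $K$ which are linearly independent over $\Ff_q$ remain so over $K^{q^n}$ for large $n$. So $\Omega$ meets one of these graphs. Pull back $\Omega$ and $\cG$ along $1\times\Fr^n$. This does not change $\cD$, and now $\Omega$ meets the diagonal.

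After enlarging $\Ff_q$ we find a point $y\in Y(\Ff_q)$ in the domain of $\cA$ such that the open set $\Omega_y=\{z:(z,y)\in\Omega\}$ contains $y$ and has a complement of codimension at least $2$. After enlarging $\Ff_q$ again, Bertini's theorem gives a smooth curve $C\subset\Omega_y$ through $y$ which is a linear section of $Y$. The fundamental group of $C$ surjects onto that of $Y$, also geometrically. So the tensor datum restricts to $C$.

Let $\cB$ be the abelian scheme given by Theorem \ref{square} for $C$. Then $D(\cB)\cong b^*\cD$. By Lemma \ref{pairing} c) we may rescale $\Psi$ so that it corresponds to the polarization of $\cB$. Let $B/C$ be the restriction of $\cB$ to the strict transform of $C\times\{y\}$. Change $B$ by an isogeny of $p$-power degree so that $B[p^\infty]=\cG|_{C\times\{y\}}$, and multiply the polarization and $\Psi$ by a suitable power of $p$. Proposition \ref{ext}, applied to $\cG|_{\Omega_y\times\{y\}}$, extends $B$ to an open neighbourhood $U$ of $C$ in $Y$. On $C$ the sheaf $H^1(B)$ contains $\cF_1\otimes(\cF_2)_y$. Since $\pi_1(C)\to\pi_1(U)$ is surjective, the same is true on $U$.\hfill$\Box$

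\section{Applications}

Let $V$ be a symplectic space over an algebraically closed field of characteristic zero. Let $\fg\subset\mathfrak{sp}(V)$ be a semisimple Lie algebra with simple ideals $\fg_1,\dots,\fg_r$, and let $\fa_i\subset\End(V)$ be the double commutant of $\fg_i$. We define the {\em classical hull} of $\fg$ to be
$$\fg^{\cl}=\sum_{i=1}^r\,[\,\fa_i\cap\mathfrak{sp}(V),\ \fa_i\cap\mathfrak{sp}(V)\,].$$
It contains $\fg$. In contrast to the Lefschetz algebra, which is formed in the same way from the double commutant of all of $\fg$, it preserves the tensor decompositions of $V$.

We call $\fg$ {\em of standard type} if for each $i$ there is an irreducible $\fg_i$-module $U_i$ with two properties: $\fg_i$ is $\mathfrak{sl}(U_i)$, $\mathfrak{sp}(U_i)$ or $\mathfrak{so}(U_i)$, and every nontrivial irreducible $\fg_i$-submodule of $V$ is isomorphic to $U_i$ or $U_i^\vee$.

\begin{lemm}\label{std}
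If $\fg$ is of standard type, then $\fg^{\cl}=\fg$.
\end{lemm}

{\em Proof.} The algebra $\fa_i$ is the product of the algebras $\End(U)$ for the distinct irreducible $\fg_i$-modules $U$ in $V$. The symplectic adjoint is $-1$ on $\fg_i$, so it induces transposition $\End(U)\to\End(U^\vee)$. Hence $\fa_i\cap\mathfrak{sp}(V)$ is $\mathfrak{sp}(U_i)$ or $\mathfrak{so}(U_i)$ if $U_i$ is self-dual, and $\mathfrak{gl}(U_i)$ otherwise.\hfill$\Box$

Now let $\cA$ be a polarized abelian scheme over a smooth connected variety $Y$, and let $x$ be a closed point with supersingular fibre. We enlarge $\Ff_q$ so that $x$ is rational and the Frobenius of $\cA_x$ is a scalar. Let $R$ be the opposite algebra of $\End^0(\cA_x)$. For $v\neq p$ let $V_v$ be the first \'etale cohomology of $\cA_x$ with coefficients in $\Qb_v$. Let $V_p$ be its first crystalline cohomology, with scalars extended to $\Qb_p$. Then $R\otimes\Qb_v=\End(V_v)$ for all $v$, and the Rosati involution of $R$ induces the symplectic adjoint. Let $\fg_v\subset\mathfrak{sp}(V_v)$ be the monodromy algebra of $\cA$. For $v=p$ this is the overconvergent one.

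\begin{thm}\label{hull}
There is a Lie subalgebra $\fh\subset R$ over $\Qq$ such that $\fh\otimes\Qb_v=\fg_v^{\cl}$ for every prime $v$, including $v=p$.
\end{thm}

{\em Proof.} There is a smooth curve $X\to Y$ through $x$ on which the $\ell$-adic monodromy is the same \cite[Thm.\ 2.15, Prop.\ 2.17]{drinfeld}. By Theorem \ref{comp} c) the dimension of $\fg_v$ does not depend on $v$, so no $\fg_v$ changes under restriction to $X$. We may therefore assume that $Y=X$ is a curve. We will freely pass to finite \'etale covers, with a rational point above $x$.

Let $\fg_1,\dots,\fg_r$ be the simple ideals of $\fg_\ell$; we may assume $r\ge1$. The connected arithmetic monodromy group is covered, with finite kernel, by the product of a torus and the simply connected groups of the $\fg_i$. An open subgroup of the image of $\pi_1(X)$ lifts to this cover. So after a finite \'etale cover we can write
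$$H^1(\cA)=\bigoplus_j\cF^j,\qquad\cF^j=\cF^j_1\otimes\dots\otimes\cF^j_r,$$
where $\cF^j$ is Lie irreducible and $\fg_\ell$ acts on $\cF^j_i$ through $\fg_i$. We may assume that the factors of rank one are constant and that $\det\cF^j_i$ has finite order for $i\ge2$. For a large CM field $E$, Galois over $\Qq$, the abelian scheme $\cA\otimes\cO_E$ is isogenous to a product of abelian schemes $\cA^j$ with $E$-structure and $H_\iota(\cA^j)=\cF^j$. For each $\tau:E\to\Qb_v$ we fix isomorphisms $H_\tau(\cA^j)\cong\bigotimes_i\cF^j_{i,\tau}$. They are unique up to scalars, and they give
\begin{equation}\label{dec}
V_v=\bigoplus_j\bigotimes_i(\cF^j_{i,\tau})_x.
\end{equation}

{\bf Claim.} After a further cover and an enlargement of $E$, there are for all $i,j$ an abelian scheme $\cB^j_i/X$ with $E$-structure, an $E$-quasi-isogeny between $(\cB_i^j)_x$ and $\cA^j_x$, and isomorphisms
$$H_\tau(\cB^j_i)\cong\cF^j_{i,\tau}\otimes\bigotimes_{k\neq i}(\cF^j_{k,\tau})_x$$
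for all $\tau$, which at $x$ are compatible with the quasi-isogeny and with (\ref{dec}).

Put $\cF'=\cF^j_i$ and $\cF''=\bigotimes_{k\neq i}\cF^j_k$. If $\cF'$ has rank one, take the constant abelian scheme $\cA^j_x\times X$. If $\cF''$ has rank one, take $\cA^j$. Otherwise apply Lemma \ref{exist} and Theorem \ref{square} to $\cF'$ and $\cF''$ on the compactification $\overline X$ of $X$. The twists in Lemma \ref{exist} do not affect the external product, and the abelian scheme of the tensor datum is $E$-isogenous to $\cA^j$ by Theorem \ref{tate}. We get $b:S\to\overline X\times\overline X$, an abelian scheme $\cB/S$ and isomorphisms $\kappa_\tau:H_\tau(\cB)\to b^*(\cF'_\tau\boxtimes\cF''_\tau)$. By Schur's lemma we can scale $\kappa_\tau$ so that on the diagonal it gives the chosen decomposition of $H_\tau(\cA^j)$. Let $\cB^j_i$ be the restriction of $\cB$ to the strict transform of $X\times\{x\}$.

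The strict transforms of the diagonal and of $X\times\{x\}$ meet the connected fibre $b^{-1}(x,x)$ in points $z_0$ and $z_1$. It remains to find an $E$-quasi-isogeny $\cB_{z_0}\to\cB_{z_1}$ which every $\kappa_\tau$ turns into the identity. If the fibre is a point, there is nothing to do. Otherwise enlarge $\Ff_q$ and join $z_0$ to $z_1$ by a chain of smooth components of the fibre. Let $W$ be one of them and $z\in W(\Ff_q)$. The sheaf $H^1(\cB)|_W$ is constant. By Theorem \ref{tate} restriction to $z$ is therefore a bijection
$$\Hom^0(\cB_z\times W,\cB|_W)\to\End^0(\cB_z).$$
The preimage of the identity is an $E$-linear quasi-isogeny. Under $\kappa_\tau$ it becomes an endomorphism of a constant object on $W$ which is the identity at $z$, hence everywhere. We compose these quasi-isogenies along the chain. This proves the Claim.

Put $\cB_i=\prod_j\cB^j_i$, and identify its fibre at $x$ with $\cA_x\otimes\cO_E$ up to isogeny. Let $\fg_{i,\tau}\subset\End(V_v)$ be the monodromy algebra of $H_\tau(\cB_i)$. It acts on (\ref{dec}) through the $i$-th tensor factors, so these algebras commute for different $i$. The monodromy algebra of $\bigoplus_{i,j}\cF^j_{i,\tau}$ surjects onto $\fg_v$ and onto each $\fg_{i,\tau}$, and the first map is the sum of the others. Hence $\fg_v\subset\sum_i\fg_{i,\tau}$. By construction $\fg_{i,\iota}=\fg_i$. By Theorem \ref{comp} c) each $\fg_{i,\tau}$ is simple of dimension $\dim\fg_i$, and $\dim\fg_v=\sum_i\dim\fg_i$. So for every $\tau$ the $\fg_{i,\tau}$ are exactly the simple ideals of $\fg_v$.

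Pass to a cover on which the geometric monodromy groups of the $H_\iota(\cB_i)$ are connected. Let $\fc_i\subset R\otimes E$ be the algebra of $E$-linear elements of $\End^0(\cB_i)$, restricted to $x$. The group $\pi_1(X)$ is topologically generated by its geometric part and the Frobenius at $x$, which acts as a scalar. So by Theorem \ref{tate} the algebra $\fc_i\otimes_{E,\iota}\Qb_\ell$ is the commutant of $\fg_i$. For any $\tau$ the algebra $\fc_i\otimes_{E,\tau}\Qb_v$ commutes with $\fg_{i,\tau}$. By Theorem \ref{comp} c) it has the dimension of the commutant, so it is the commutant.

In the commutant of $\fc_i$ in $R\otimes E$ take the elements which are skew for the Rosati involution, form their derived Lie algebra, and sum over $i$. Call the result $\fh_E$. We have shown that $\fh_E\otimes_{E,\tau}\Qb_v=\fg_v^{\cl}$ for every $v$ and every $\tau:E\to\Qb_v$. The right hand side does not depend on $\tau$. So $\fh_E$ is stable under $\mathrm{Gal}(E/\Qq)$ and descends to a subalgebra $\fh\subset R$.\hfill$\Box$

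\begin{coro}\label{ssmt}
Let $\cA$ be an abelian scheme over a smooth connected variety over a finite field, with a supersingular fibre $\cA_x$. Assume that $\fg_\ell$ is of standard type for one prime $\ell\neq p$. Then there is a connected semisimple $\Qq$-subgroup $H$ of the unit group of $R$ such that, for every prime $v$, the group $H_{\Qb_v}$ is the identity component of the $v$-adic geometric monodromy group of $\cA$.
\end{coro}

{\em Proof.} By Theorem \ref{comp} c) all $\fg_v$ are of standard type. Lemma \ref{std} and Theorem \ref{hull} give $\fh\otimes\Qb_v=\fg_v$ for all $v$. Thus $\fh$ is semisimple, and we let $H$ be the connected subgroup with Lie algebra $\fh$.\hfill$\Box$

\section{Appendix. Proof of Theorem \ref{alg}}

Let $C\subset Y$ be a positive curve and put $d=\dim Y$. We use two properties of $C$.

\begin{lemm}\label{growth}
For every line bundle $L$ on $\hat Y$ we have $\dim H^0(\hat Y,L^m)=O(m^d)$ as $m\to\infty$.
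\end{lemm}

{\em Proof.} In case i) filter $\cO_{\hat Y}$ by the ideals $\cO(-jH)$, and refine the filtration by removing one component of $H$ at a time. For each $j$ this gives a bounded number of graded pieces of $L^m$. Each is a line bundle on some $C_k$ of degree at most $e(m+1)-j$, where $e$ is a constant. In case ii) filter by the powers of the ideal of $C$. The $j$-th graded piece of $L^m$ is a sum of $O((j+1)^{d-2})$ line bundles on $C$, whose degrees satisfy the same bound. In both cases only the pieces with $j\le e(m+1)$ have sections, and each line bundle has $O(m)$ of them.\hfill$\Box$

\begin{lemm}\label{conn}
Let $Z$ be an integral projective variety and $Z\to Y$ a surjective, generically finite morphism. Then the preimage of $C$ is connected.
\end{lemm}

{\em Proof.} In case ii) apply the connectedness theorem \cite[Thm.\ 2.1]{fl} to a geometric component of $Z$. In case i) we may replace $Z$ by a resolution. The pullback of $H$ is an effective nef divisor with positive square. Suppose it is a sum of two nonzero effective divisors with disjoint supports. Then both are nef, and one of them has positive square. By the Hodge index theorem the other one is numerically trivial, which is absurd.\hfill$\Box$

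{\em Proof of Theorem \ref{alg}.} Let $U'\to U$ be a connected finite \'etale cover of an open neighbourhood of $C$. Lemma \ref{conn}, applied to the normalization of $Y$ in $U'$, shows that $U'$ remains connected over $C$. This proves the assertion on fundamental groups.

Let $f:\hat Y\to M$ be a morphism to a quasi-projective scheme, and let $\overline M$ be a projective closure of $M$. Let $Z_0\subset Y\times\overline M$ be the smallest closed subscheme through which the graph of $f$ factors. The formal scheme $\hat Y$ is regular and connected. So the ring of each connected affine open subset is a normal domain, and a section of a line bundle which vanishes on one such subset vanishes everywhere. The homogeneous coordinate ring of $Z_0$ therefore embeds into the domain $\bigoplus_mH^0(\hat Y,L^m)$, where $L$ is the pullback of a very ample bundle. Hence $Z_0$ is integral. It dominates $Y$, and by Lemma \ref{growth} it has dimension $d$.

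Let $Z$ be the normalization of $Z_0$. By normality $\hat Y\to Z_0$ lifts to a morphism $s:\hat Y\to Z$ over $Y$. For a closed point $y\in C$, the map $\hat\cO_{Z,s(y)}\to\hat\cO_{Y,y}$ is a surjection between domains of dimension $d$, hence an isomorphism. So $Z\to Y$ is \'etale along $s(C)$, and $s(C)$ is open and closed in the preimage of $C$. By Lemma \ref{conn} it is the whole preimage. The proper morphism $Z\to Y$ is therefore finite \'etale of degree one over an open neighbourhood $U$ of $C$. Its inverse gives a morphism $U\to\overline M$ which extends $f$, and after shrinking $U$ the image lies in $M$.\hfill$\Box$

\end{document}
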